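\documentclass[reqno,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\ip}[2]{\left(#1\,\middle|\,#2\right)}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gr}{gr}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\begin{document}
\title{Localization for the Anderson Model on Trees of Subexponential Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove exponential dynamical localization, at all energies and any disorder, for the Anderson model on every tree of subexponential growth. The single-site distribution may be anything other than a point mass. On trees of exponential growth we obtain the same conclusion at large disorder, provided the atoms of the distribution are small.
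\end{abstract}

\section{Introduction}

This paper asks how much of one-dimensional localization survives on a tree that branches slowly. On $\bbZ$, the Anderson model has pure point spectrum at any disorder, even if the potential takes only two values \cite{ckm}. On the Bethe lattice it has absolutely continuous spectrum at weak disorder \cite{klein}. Breuer \cite{breuer} studied the intermediate trees $\Gamma_{k,\gamma}$, in which the edges of the $n$th generation of a $k$-ary tree are stretched into segments of length $[\gamma^n]$. For $\gamma>1$ he proved localization at any disorder, for single-site distributions with a bounded density and a finite moment of positive order. His argument uses the long unbranched segments of $\Gamma_{k,\gamma}$, and he left the Bernoulli case open. We show that the density, the moment and the segments can all be dispensed with. It is enough that the volume of balls grows subexponentially.

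We begin with some terminology. Let $\Gamma$ be a locally finite tree, identified with its set of vertices, with root $O$ and graph distance $d$. Put $B(x,r)=\{y\mid d(x,y)\le r\}$. The \emph{growth rate}
\[
\gr(\Gamma)=\limsup_{r\to\infty}\frac{\log\#B(O,r)}{r}
\]
does not depend on the root. We say that $\Gamma$ has \emph{subexponential growth} if $\gr(\Gamma)=0$. The degrees of the vertices need not be bounded.

The symbol $\Delta$ stands for either of the two Laplacians
\[
(\Delta f)(x)=\sum_{y:\,d(x,y)=1}f(y),\qquad
(\Delta f)(x)=\sum_{y:\,d(x,y)=1}\big(f(y)-f(x)\big).
\]
Given independent real random variables $\{V(x)\}_{x\in\Gamma}$ and $\lambda>0$, the Anderson model is the operator
\[
H=\Delta+\lambda V
\]
on $\ell^2(\Gamma)$. If $\gr(\Gamma)<\infty$, it is essentially self-adjoint on the finitely supported functions for every $V$ (see Section 2). We measure localization by the eigenfunction correlator
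\[
Q(x,y)=\sup_{|f|\le1}\big|\ip{\delta_x}{f(H)\delta_y}\big|,
\]
where the supremum is over Borel functions. It dominates $|\ip{\delta_x}{e^{-itH}\delta_y}|$ for all $t$.

Let $V'$ be an independent copy of $V$. Our assumption is that, for some $0<a\le b<\infty$ and $p>0$,
\begin{equation}\label{nondeg}
\bbP\big(a\le|V(x)-V'(x)|\le b\big)\ge p\qquad\text{for all }x\in\Gamma .
\end{equation}
Every i.i.d.\ potential that is not almost surely constant satisfies \eqref{nondeg}. The condition persists when an arbitrary deterministic potential, bounded or not, is added to $V$.

We can now state the main theorem.

\begin{theorem}\label{localization}
Assume \eqref{nondeg} and let $\lambda>0$. There are $m>0$ and $C<\infty$, depending only on $\lambda,a,b,p$, such that the following holds on every tree with $\gr(\Gamma)<m$, and in particular on every tree of subexponential growth. For all $x,y\in\Gamma$,
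\begin{equation}\label{main}
\bbE\,Q(x,y)\le C A_x^2\,e^{-3m\,d(x,y)},\qquad A_x=\sup_{r\ge0}e^{-mr}\#B(x,r)<\infty .
\end{equation}
Almost surely, $H$ has pure point spectrum, with an orthonormal basis of eigenfunctions $\psi$ that satisfy $|\psi(y)|\le C_\psi e^{-m\,d(O,y)}$.

For $\lambda\le1$ one may take $m=c\lambda^2/\log(2/\lambda)$, with $c=c(a,b,p)>0$.
\end{theorem}

Trees that grow faster are covered at large disorder.

\begin{theorem}\label{large}
For every $m>0$ there is $\varepsilon>0$ with the following property. If $\gr(\Gamma)<m$, and the $V(x)$ are independent with
\[
\bbP\big(|\lambda V(x)-t|\le1\big)\le\varepsilon\qquad\text{for all }x\in\Gamma,\ t\in\bbR,
\]
then \eqref{main} holds with $C=C(m)$, and so does the almost sure statement that follows it.
\end{theorem}

\begin{remarks}
1. The trees $\Gamma_{k,\gamma}$ with $\gamma>1$ have polynomial growth. Theorem \ref{localization} therefore settles the Anderson--Bernoulli question of \cite{breuer}.

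2. The theorem appears to be new even for $\Gamma=\bbZ$. For singular distributions, Carmona, Klein and Martinelli \cite{ckm} require a finite moment of positive order. Hurtado \cite{hurtado} weakened this to $\bbE(\log^+|V|)^q<\infty$ for some $q>11$. Gorodetski and Kleptsyn \cite{gk1} treat bounded potentials that are not identically distributed. Here no condition on the tails is needed.

3. No positive growth rate works for all $\lambda$. Halasan \cite[Theorem 2]{halasan} subdivides the two forward edges at each vertex of the binary tree by $n_1\ne n_2$ new vertices. She proves that the Anderson model on the resulting tree has absolutely continuous spectrum at weak disorder, for instance for bounded i.i.d.\ potentials. The growth rate of these trees tends to $0$ as $n_1,n_2\to\infty$.

4. The Lyapunov exponent on $\bbZ$ is of order $\lambda^2$ inside the band \cite{pf}, so one cannot expect $m$ to be of larger order than $\lambda^2$. We do not know whether the logarithm in Theorem \ref{localization} can be removed.

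5. Theorem \ref{large} gives complete localization on the Bethe lattice, for large $\lambda$, for every i.i.d.\ potential whose atoms have mass less than $\varepsilon$. The fractional moment method \cite{am} requires H\"older continuity of the distribution. On $\bbZ^d$, uniform distributions on many points were treated by Imbrie \cite{imbrie}.

6. We speak of a basis because eigenvalues may have infinite multiplicity. Two leaves with a common neighbor and equal potentials carry an eigenfunction, and with a Bernoulli potential this can happen infinitely often.
\end{remarks}

The last remark also shows that no Wegner estimate is available. Our substitute is Proposition \ref{geodesics}. It says that a product of one-dimensional transfer matrices is exponentially unlikely to bring one given hyperbolic geodesic near another, whatever real numbers are added to the potential. The side branches of a path in $\Gamma$ act through such additions. We deduce that, on every scale around a fixed energy, the Green function at a vertex hardly depends on distant parts of the tree. An eigenfunction that is large at two distant vertices contradicts this, at an energy determined by an independent part of the tree.

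The factorization of the Green function along a path is classical; see \cite{klein,canopy}. Aizenman and Warzel \cite{canopy} used it, for distributions with a bounded density and under a further continuity assumption, to prove localization on the canopy tree. Singular distributions on trees were treated in \cite{dfs} for radial disorder, where the problem reduces to half-lines. The averaged unitary operators in Lemma \ref{link} follow Shubin, Vakilian and Wolff \cite{svw}. The use of Schottky sets to avoid moment conditions comes from Gou\"ezel \cite{gouezel}, although we replace his pivoting argument by a contraction in quadratic variation. Related anti-concentration bounds for non-stationary products, under compactness or moment assumptions, are in \cite{gk2,gkm}. Conditioning down to two-point distributions is as in \cite{agkw}.

\section{Proof of Theorems \ref{localization} and \ref{large}}

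Write $H$ as the adjacency operator plus a potential $W$. Thus $W=\lambda V$, with the degree subtracted in the case of the second Laplacian.

Let $\dist$ be the hyperbolic distance on the upper half-plane $\bbC_+$, and let $\bbT=\bbR\cup\{\infty\}$ be its boundary. The imaginary axis $\ell_0$ is a geodesic, and $\cosh\dist(z,\ell_0)=|z|/\Ima z$. For real $\xi$, the map
\[
\phi_\xi(z)=\xi-1/z
\]
is an isometry of $\bbC_+$ and a homeomorphism of $\bbT$. The one-dimensional input is the following bound, which is proved in Section 3.

\begin{proposition}\label{geodesics}
Let $\xi_1,\dots,\xi_n$ be independent real random variables, with independent copies $\xi_j'$. Assume one of the following:
\begin{itemize}
\item[(a)] $\bbP(\alpha\le|\xi_j-\xi_j'|\le\beta)\ge p>0$ for all $j$, where $0<\alpha\le\beta<\infty$;
\item[(b)] $\bbP(|\xi_j-t|\le1)\le\varepsilon<1/16$ for all $j$ and $t$.
\end{itemize}
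Put $\Phi=\phi_{\xi_n}\circ\dots\circ\phi_{\xi_1}$. There are $C_0,\mu>0$, depending only on $\alpha,\beta,p$ or on $\varepsilon$, such that for any geodesics $\ell,\ell'$ and any $R\ge1$,
\[
\bbP\big(\dist(\Phi\ell,\ell')\le\log R\big)\le C_0Re^{-\mu n}.
\]
One may take $\mu=c(p)\min(\alpha,1)^2/\log(1+\beta+4/\alpha)$ in case (a), and $\mu=\frac18\log\frac1{16\varepsilon}$ in case (b).
\end{proposition}

We apply this to $\xi_j=d_j-W(x_j)$, where the $x_j$ are distinct vertices and the $d_j$ are arbitrary real constants. For Theorem \ref{localization} we use (a), with $\alpha=\lambda a$ and $\beta=\lambda b$. For Theorem \ref{large} we use (b), with $\varepsilon=e^{-8000m}/16$. In both cases we take
\[
m=\mu/1000 ,
\]
which gives the stated size of $m$ for small $\lambda$. From here on the two proofs coincide. In this section $C$ denotes constants that depend only on $C_0$ and $\mu$.

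For a finite subtree $\Lambda$, let $H_\Lambda$ be the compression of $H$ to $\ell^2(\Lambda)$, and put
\[
G_\Lambda(x,y;z)=\ip{\delta_x}{(H_\Lambda-z)^{-1}\delta_y},\qquad G_\emptyset=0 .
\]
Fix a path $x_1,\dots,x_n$ in $\Lambda$ and let $N=\#\Lambda$. For $1\le j<n$, let $\Lambda_j$ be the component of $x_1$ after the edge $(x_j,x_{j+1})$ is deleted. Set $\Lambda_0=\emptyset$ and $\Lambda_n=\Lambda$. By the Schur complement formula, the functions $M_j(z)=-1/G_{\Lambda_j}(x_j,x_j;z)$ satisfy
\begin{equation}\label{recursion}
M_j=F_j-\frac1{M_{j-1}},\qquad F_j(z)=z-W(x_j)+\sum_i\frac{c_{ji}}{e_{ji}-z},
\end{equation}
with $1/M_0=0$. Here $c_{ji}\ge0$, and the $e_{ji}$ are the eigenvalues of the side branches at $x_j$. These numbers do not depend on the potential on the path, and there are fewer than $N$ poles $e_{ji}$ in total.

Put $u_j=M_1\cdots M_{j-1}$, with $u_1=1$, and $g_j(z)=G_{\Lambda_j}(x_1,x_1;z)$. The resolvent identity gives
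\begin{equation}\label{product}
G_{\Lambda_j}(x_1,x_j;z)=-\frac1{u_{j+1}},\qquad g_j-g_{j-1}=-\frac1{u_ju_{j+1}} .
\end{equation}
We write $g_j(z)=\int(t-z)^{-1}d\sigma_j(t)$, so that $\sigma_j$ is a probability measure for $j\ge1$, and $\sigma_0=0$. The quantity we shall estimate is
\begin{equation}\label{tau}
\tau_j(z)=\Ima z\,|g_j(z)-g_{j-1}(z)|=\frac{\Ima z}{|u_j(z)u_{j+1}(z)|}\le2 .
\end{equation}

These formulas also give essential self-adjointness. Since $|M_j(i\eta)|\ge\eta$, we have $|G_\Lambda(x,y;i\eta)|\le\eta^{-d(x,y)-1}$. Suppose that $\varphi\in\ell^2(\Gamma)$ solves $H\varphi=i\eta\varphi$ pointwise. Restricting the equation to $B(x,r)$ gives
\[
|\varphi(x)|\le\#B(x,r+1)\,\eta^{-r-1}\|\varphi\| .
\]
For $\eta>e^{\gr(\Gamma)}$ this forces $\varphi=0$. As $H$ is real, both deficiency indices vanish.

Call $W$ \emph{generic} on $\Lambda$ if no two disjoint subtrees of $\Lambda$ have a common eigenvalue. In that case the eigenfunctions of every subtree vanish nowhere. Indeed, otherwise there is a vertex $v$ where the eigenfunction is zero, next to a vertex where it is not. By the equation at $v$ there are two such neighbors, and the branches containing them share the eigenvalue. Let
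\[
S_\Lambda(x,y)=\max|\psi(x)\psi(y)|,
\]
the maximum being over the normalized eigenfunctions of $H_\Lambda$. Both of our theorems follow from the next one.

\begin{theorem}\label{eigen}
If $\gr(\Gamma)<m$ and $W$ is almost surely generic on the finite subtree $\Lambda$, then
\[
\bbE\,S_\Lambda(x,y)\le CA_xe^{-4m\,d(x,y)}\qquad\text{for all }x,y\in\Lambda .
\]
\end{theorem}

\begin{proof}[Proof of Theorems \ref{localization} and \ref{large}]
Let $\Lambda$ be as in Theorem \ref{eigen}, and let $\{\psi_k\}$ be an orthonormal eigenbasis of $H_\Lambda$. The correlator $Q_\Lambda$ of $H_\Lambda$ satisfies
\[
Q_\Lambda(x,y)\le\sum_{w\in\Lambda}\sum_k|\psi_k(w)|^2|\psi_k(x)\psi_k(y)| .
\]
The inner sum is at most $S_\Lambda(x,y)$. It is also at most $S_\Lambda(x,w)$, because $\sum_k|\psi_k(w)\psi_k(y)|\le1$. We use the first bound when $d(x,w)\le d(x,y)$, and the second otherwise. Since $\#B(x,r)\le A_xe^{mr}$, we get
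\begin{equation}\label{finiteQ}
\bbE\,Q_\Lambda(x,y)\le CA_x^2e^{-3m\,d(x,y)} .
\end{equation}

Lebesgue almost every potential on a finite tree is generic, since adding a constant on one subtree translates its spectrum. By Fubini's theorem there are deterministic $U_l$ on $B(x,l)$, with $|U_l|\le1/l$, such that $W+U_l$ is almost surely generic on $B(x,l)$. A deterministic shift does not affect $C_0$ or $\mu$, so \eqref{finiteQ} applies to $H_{B(x,l)}+U_l$. These operators, extended by zero, converge to $H$ on a core, and hence in the strong resolvent sense. In the definition of $Q$ it suffices to take continuous $f$ of compact support, so $Q$ is lower semicontinuous under this convergence. Fatou's lemma now gives \eqref{main}.

By \eqref{main}, almost surely $\sum_ye^{m\,d(x,y)}Q(x,y)<\infty$ for every $x$. The orbit $\{e^{-itH}\delta_x\}_{t\in\bbR}$ is then precompact, so $\delta_x$ lies in the pure point subspace by the RAGE theorem (see \cite{book}). The projections of the $\delta_x$ onto a given eigenspace span it, and they are bounded pointwise by $Q(x,\cdot)$. The Gram--Schmidt procedure produces the required basis.
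\end{proof}

We prepare the proof of Theorem \ref{eigen} with three lemmas. The first controls $\tau_n$ on an entire vertical line.

\begin{lemma}\label{vertical}
Let $0\le k<n$, and fix the potential at all vertices of $\Lambda$ except $x_{k+1},\dots,x_n$. For $E\in\bbR$ and $0<\delta\le1$,
\[
\bbP\big(\tau_n(E+i\eta)\ge\delta\text{ for some }\eta>0\big)\le CN\delta^{-2}e^{-\mu(n-k)} .
\]
\end{lemma}

\begin{proof}
For $z=E+i\eta$, put
\[
\xi_j=E-W(x_j)+\sum_{i:\,|e_{ji}-E|>\eta}\frac{c_{ji}}{e_{ji}-E}.
\]
For real $s$ we have
\[
\Big|\frac{s}{s^2+\eta^2}-\frac{1_{\{|s|>\eta\}}}{s}\Big|\le\frac{\eta}{s^2+\eta^2},
\]
where the second term on the left is read as $0$ for $|s|\le\eta$. Hence $|\Rea F_j(z)-\xi_j|\le\Ima F_j(z)-\eta$. Set $q_0=i\eta$, and $q_j=-1/M_j(z)$ for $j\ge1$. Then \eqref{recursion} reads
\[
M_j=\xi_j+q_{j-1}+\zeta_j,\qquad|\Rea\zeta_j|\le\Ima\zeta_j .
\]
Integrating the hyperbolic metric along a straight segment gives
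\[
\dist(M_j,\xi_j+q_{j-1})\le\sqrt2\,\log\frac{\Ima M_j}{\Ima q_{j-1}} .
\]
The product of these ratios over $j\le n$ is $1/w$, where $w=\eta/(|u_n|^2\Ima M_n)\le1$. Let $\tilde M=\phi_{\xi_n}\circ\dots\circ\phi_{\xi_1}(i/\eta)$. The maps $\phi_\xi$ are isometries, so the errors add up, and
\[
\dist(M_n,\tilde M)\le\sqrt2\log(1/w).
\]
On the other hand, $\tau_n=w\Ima M_n/|M_n|$. Thus $\tau_n\le w$ and $\dist(M_n,\ell_0)\le\log(2w/\tau_n)$. It follows that $\dist(\tilde M,\ell_0)\le\log(2/\tau_n^2)$.

So $\tau_n(z)\ge\delta$ implies
\[
\dist\big(\phi_{\xi_n}\circ\dots\circ\phi_{\xi_{k+1}}(\ell),\ell_0\big)\le\log(2\delta^{-2}),
\qquad\ell=\phi_{\xi_k}\circ\dots\circ\phi_{\xi_1}(\ell_0).
\]
As $\eta$ varies, the vector $(\xi_j+W(x_j))_{j\le n}$ takes at most $N$ values, and these are determined by the fixed part of the potential. Apply Proposition \ref{geodesics} to each of them.
\end{proof}

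Next we widen the line to the cone
\[
\mathcal C_K(E)=\{z\in\bbC_+\mid|\Rea z-E|\le K\Ima z\}.
\]

\begin{lemma}\label{cone}
For $n\ge2$, $E\in\bbR$ and $K\ge1$,
\[
\bbE\sup_{z\in\mathcal C_K(E)}\tau_n(z)\le CNKe^{-\mu n/12}.
\]
\end{lemma}

\begin{proof}
Let $k=\lfloor n/2\rfloor$, $0<\delta<1$ and $L=100K/\delta$. Let $\mathcal E$ be the set of numbers $E+r\delta2^l/8$, where $r,l$ are integers, $|r|\le16K/\delta$, and
\[
|t-E|/(2L^2)\le2^l\le L^2|t-E|
\]
for some eigenvalue $t$ of $H_{\Lambda_k}$. This set has at most $CNL^2$ elements, and it does not depend on the potential at $x_{k+1},\dots,x_n$. Consider the conditions
\begin{align}
\tau_j(E+i\eta)&<\delta/(100n)&&\text{for all }\eta>0,\ k<j\le n,\label{good1}\\
\tau_n(E'+i\eta)&<\delta/2&&\text{for all }\eta>0,\ E'\in\mathcal E.\label{good2}
\end{align}
We apply Lemma \ref{vertical} to each $\Lambda_j$, with no site of the path fixed, for \eqref{good1}. We apply it to $\Lambda$, with the present $k$, for \eqref{good2}. Both conditions then hold outside an event of probability at most
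\begin{equation}\label{badprob}
C\big(n^3N+N^2L^2\big)\delta^{-2}e^{-\mu n/2}\le CN^2K^2\delta^{-4}e^{-5\mu n/12}.
\end{equation}
We claim that they imply $\tau_n<\delta$ on $\mathcal C_K(E)$. Fix $z$ in the cone, and let $\eta=\Ima z$.

Suppose first that $H_{\Lambda_k}$ has an eigenvalue $t$ with $\eta/L^2\le|t-E|\le L^2\eta$. Taking $2^l\le\eta<2^{l+1}$, we find $E'\in\mathcal E$ with $|E'-\Rea z|\le\delta\eta/8$. At height $\eta$ we have $|g_n'-g_{n-1}'|\le2/\eta^2$. So \eqref{good2} gives $\tau_n(z)<\delta/2+\delta/4$.

Suppose now that there is no such eigenvalue. Put
\[
h_j(s)=s\Ima g_j(E+is)=\int\frac{s^2}{(t-E)^2+s^2}\,d\sigma_j(t).
\]
Then $h_k(L\eta)-h_k(\eta/L)\le L^{-2}$. Let $j\in\{n-1,n\}$. By \eqref{good1}, $|h_j-h_k|\le\delta/100$ everywhere, so
\[
h_j(L\eta)-h_j(\eta/L)\le L^{-2}+\delta/50 .
\]
The integrand of this difference is nonnegative, and it is at least $3/5$ on the set $\{2\eta/L\le|t-E|\le L\eta/2\}$. That set therefore has $\sigma_j$-measure at most $\delta/25$. Let $w_j=\sigma_j\{|t-E|<2\eta/L\}$. Splitting the integral for $g_j$ into the inner, middle and outer regions, we obtain
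\[
\Big|\eta g_j(\zeta)-\frac{\eta w_j}{E-\zeta}\Big|\le\frac2L+\frac\delta{25}+\frac4L\le\frac\delta{10}
\qquad\text{for }\zeta=z\text{ and }\zeta=E+i\eta .
\]
Consequently
\[
\tau_n(z)\le|w_n-w_{n-1}|+\delta/5\le\tau_n(E+i\eta)+2\delta/5<\delta,
\]
and the claim is proved.

The expectation in the lemma is thus at most $\delta$ plus twice \eqref{badprob}. Choose $\delta=NKe^{-\mu n/12}$. If this number is not less than $1$, the lemma follows from \eqref{tau}.
\end{proof}

The third lemma removes the dependence on the size of $\Lambda$.

\begin{lemma}\label{local}
For any finite subtree $\Lambda\ni y$, any integer $r\ge0$, any $E\in\bbR$ and any $K\ge1$,
\[
\bbE\sup_{z\in\mathcal C_K(E)}\Ima z\,\big|G_\Lambda(y,y;z)-G_{\Lambda\cap B(y,r)}(y,y;z)\big|\le CKA_y^2e^{-\mu r/14}.
\]
\end{lemma}

\begin{proof}
Starting from $\Lambda\cap B(y,r)$, add the other vertices of $\Lambda$ one at a time, in order of distance from $y$. A vertex $v$ with $d(y,v)=s$ is added as a leaf of a subtree of $B(y,s)$. The resulting change in $\Ima z\,G(y,y;z)$ has modulus $\tau_{s+1}(z)$, computed in that subtree along the path from $y$ to $v$. By Lemma \ref{cone}, the left side is at most
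\[
CK\sum_{s>r}\big(\#B(y,s)\big)^2e^{-\mu s/12}\le CKA_y^2\sum_{s>r}e^{(2m-\mu/12)s}.
\]
Since $m=\mu/1000$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eigen}]
Let $x=x_1,\dots,x_n=y$ be the path from $x$ to $y$. We may assume $n\ge4$. For $1\le k<n$, put
\[
\tau_k^*(z)=\Ima z\,\big|G_{\Lambda\setminus\Lambda_k}(y,y;z)-G_{\Lambda\setminus\Lambda_{k+1}}(y,y;z)\big| .
\]
This is $\tau_{n-k}$ for the reversed path. The functions $\tau_k$ and $\tau_k^*$ depend on the potential on opposite sides of the edge $(x_k,x_{k+1})$.

Let $0<\delta\le1$, and suppose that $S_\Lambda(x,y)\ge\delta$. There is then a real normalized eigenfunction $\psi$, with eigenvalue $E$, such that $|\psi(x)|,|\psi(y)|\ge\delta$. Write $\psi_j=\psi(x_j)$. For $j<n$, the restriction of $\psi$ to $\Lambda_j$ solves
\[
(H_{\Lambda_j}-E)\psi=-\psi_{j+1}\delta_{x_j}.
\]
The number $E$ is not an eigenvalue of $H_{\Lambda_j}$. Otherwise, pairing this equation with a corresponding eigenfunction $\varphi$ would give $\varphi(x_j)\psi_{j+1}=0$, contrary to genericity. Therefore
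\[
M_j(E)=\frac{\psi_{j+1}}{\psi_j},\qquad M_j'(E)=\frac1{\psi_j^2}\sum_{v\in\Lambda_j}\psi(v)^2\le\frac1{\psi_j^2}.
\]
Since $M_j$ is a rational Herglotz function, its partial fraction expansion shows that
\[
|M_j(E+i\eta)-M_j(E)|\le\eta M_j'(E).
\]
Choose $k<n$ to minimize $|\psi_k\psi_{k+1}|$, and put
\[
\eta=|\psi_k\psi_{k+1}|/n,\qquad z=E+i\eta .
\]
Then $|M_j(z)|\le(1+1/n)|M_j(E)|$ for all $j<n$. Hence
\[
|u_k(z)u_{k+1}(z)|\le e^2|\psi_k\psi_{k+1}|/\psi(x)^2,
\]
which means that $\tau_k(z)\ge\psi(x)^2/(8n)$. The same argument applies to the reversed path, with the same edge and the same $z$. So, with $\delta'=\delta^2/(8n)$, one of the events
\[
\mathcal R_k=\{\tau_k(z)\ge\delta'\text{ and }\tau_k^*(z)\ge\delta'\text{ for some }z\in\bbC_+\},\qquad1\le k<n,
\]
occurs.

Let $k\le n/2$, $K=4/\delta'$ and $\sigma=\sigma_k+\sigma_{k-1}$. For every $z\in\bbC_+$,
\[
\tau_k(z)\le\int\frac{\Ima z}{|t-z|}\,d\sigma(t)\le\sigma\{t\mid z\in\mathcal C_K(t)\}+\frac{\delta'}2 .
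\]
It follows that
\[
1_{\mathcal R_k}\le\frac2{\delta'^2}\int\sup_{z\in\mathcal C_K(t)}\tau_k^*(z)\,d\sigma(t).
\]
The measure $\sigma$ has mass at most $2$ and is independent of $\tau_k^*$. The trees $\Lambda\setminus\Lambda_k$ and $\Lambda\setminus\Lambda_{k+1}$ have the same intersection with $B(y,n-k-2)$. Applying Lemma \ref{local} to each of them, we get
\[
\bbP(\mathcal R_k)\le C\delta'^{-3}A_y^2e^{-\mu n/28}.
\]
For $k>n/2$ we exchange $x$ and $y$, and get the same bound with $A_x$. As $A_y\le A_xe^{mn}$, summing over $k$ gives
\[
\bbP\big(S_\Lambda(x,y)\ge\delta\big)\le Cn^4\delta^{-6}A_x^2e^{(2m-\mu/28)n}\le C\delta^{-6}A_x^2e^{-28mn}.
\]
Finally, $S_\Lambda\le1$, so $\bbE S_\Lambda\le\delta+\bbP(S_\Lambda\ge\delta)$. Take $\delta=A_xe^{-4mn}$. If this exceeds $1$, there is nothing to prove.
\end{proof}

\section{Proof of Proposition \ref{geodesics}}

We first reduce the proposition to a statement about the circle $\bbT$.

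\begin{proposition}\label{crossing}
Under the assumptions of Proposition \ref{geodesics}, and with $\mu$ as stated there,
\[
\bbP(\Phi s\in J,\ \Phi t\notin J)\le Ce^{-2\mu n}
\]
for all $s,t\in\bbT$ and every arc $J\subset\bbT$. The constant $C$ depends only on $\alpha,\beta,p$ or on $\varepsilon$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{geodesics}]
Write $\Phi=\Phi_2\circ\Phi_1$, where each factor contains at least $\lfloor n/2\rfloor$ of the maps. With $\iota(t)=1/t$ we have $\phi_\xi^{-1}=\iota\circ\phi_\xi\circ\iota$. So Proposition \ref{crossing} applies to $\Phi_2^{-1}$ as well as to $\Phi_1$.

Identify $\bbT$ with the unit circle by the Cayley transform, and let $|s-t|$ denote chordal distance in this proof. The independent geodesics $\Phi_1\ell$ and $\Phi_2^{-1}\ell'$ have endpoints $s_1,t_1$ and $s_2,t_2$, say. If they are at distance $r\le\log R$, then for any labeling of the endpoints
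\[
\frac{|s_1-s_2|\,|t_1-t_2|}{|s_1-t_1|\,|s_2-t_2|}\le\cosh^2(r/2)\le R .
\]
Indeed, this cross-ratio equals $\sinh^2(r/2)$ or $\cosh^2(r/2)$ for disjoint geodesics, and it is at most $1$ for intersecting ones.

Suppose that $h=|s_1-t_1|\le|s_2-t_2|$. Label $s_2,t_2$ so that $|t_1-t_2|\ge|s_2-t_2|/2$. Then $|s_1-s_2|\le2Rh$. The set $\{s\mid|s-s_1|\le2Rh\}$ is covered by $O(R)$ arcs of diameter less than $h$, which depend only on $\Phi_1$. One of these arcs contains exactly one endpoint of $\Phi_2^{-1}\ell'$. Given $\Phi_1$, this has probability at most $CRe^{-\mu n}$ by Proposition \ref{crossing}. The case $|s_1-t_1|>|s_2-t_2|$ is symmetric.
\end{proof}

To prove Proposition \ref{crossing} we use a norm that no homeomorphism of $\bbT$ changes, however large its distortion. For a symmetric Borel function $f:\bbT^2\to[0,\infty)$, let
\[
\|f\|_*^2=\sup\sum_if(s_i,t_i)^2 .
\]
The supremum is over finite families of closed arcs with disjoint interiors, and $s_i\ne t_i$ are the endpoints of the $i$th arc. For a random M\"obius map $\Psi$ of $\bbT$, let $\nu(\Psi)$ be the least constant such that
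\[
\big\|\bbE f(\Psi\,\cdot,\Psi\,\cdot)\big\|_*\le\nu(\Psi)\|f\|_*
\]
whenever $\|f\|_*<\infty$. By Minkowski's inequality $\nu(\Psi)\le1$, and $\nu$ is convex as a function of the law of $\Psi$. It is submultiplicative under composition of independent maps. It is unchanged by composition with a fixed M\"obius map on either side.

Take $f(s,t)=|1_J(s)-1_J(t)|$. An arc with $f(s_i,t_i)=1$ contains an endpoint of $J$, and each point lies in at most two arcs of a family. Hence $\|f\|_*\le2$, and
\begin{equation}\label{crossnu}
\bbP(\Phi s\in J,\ \Phi t\notin J)\le2\nu(\Phi).
\end{equation}
It therefore suffices to bound $\nu$ away from $1$ on blocks of a fixed length. The following criterion does this.

\begin{lemma}\label{pingpong}
Suppose that $\Psi(\bbT\setminus B^-)\subset B^+$, for a random set $B^-$ and a random closed arc $B^+$. Assume that $\bbP(t\in B^-)\le\epsilon$ for every $t$. Assume also that $B^+$ takes countably many values, each with probability at most $\epsilon$, and that these values split into two families of arcs with disjoint interiors. Then $\nu(\Psi)\le4\sqrt\epsilon$.
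\end{lemma}

\begin{proof}
For a closed arc $B$, define $v(B)$ in the same way as $\|f\|_*^2$, using only arcs contained in $B$. The sum of $v$ over arcs with disjoint interiors is at most $\|f\|_*^2$. So $\bbE v(B^+)\le2\epsilon\|f\|_*^2$.

Fix a family of arcs with disjoint interiors and endpoints $s_i,t_i$. Put $f_i=f(\Psi s_i,\Psi t_i)$, and let $D_i$ be the event that $s_i$ or $t_i$ lies in $B^-$. By the Cauchy--Schwarz inequality,
\[
\sum_i(\bbE f_i1_{D_i})^2\le2\epsilon\,\bbE\sum_if_i^2\le2\epsilon\|f\|_*^2 .
\]
Outside $D_i$, the image of the $i$th arc has both endpoints in $B^+$. So it either lies in $B^+$ or contains $\bbT\setminus B^+$. The second alternative occurs for at most one $i$, and then the complementary arc lies in $B^+$. Thus $\sum_if_i^21_{D_i^c}\le2v(B^+)$, and
\[
\sum_i(\bbE f_i1_{D_i^c})^2\le4\epsilon\|f\|_*^2 .
\]
The triangle inequality in $\ell^2$ completes the proof.
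\end{proof}

\begin{proof}[Proof of Proposition \ref{crossing} in case (b)]
Let $\Psi=\phi_{\xi_2}\circ\phi_{\xi_1}$. Take $B^-=\{t\mid|\xi_1-1/t|\le1\}$, and take $B^+=[2j-2,2j+2]$ when $\xi_2\in[2j-1,2j+1)$. Sorting these arcs by the parity of $j$, we get $\nu(\Psi)\le4\sqrt\varepsilon$ from Lemma \ref{pingpong}. Hence $\nu(\Phi)\le(4\sqrt\varepsilon)^{\lfloor n/2\rfloor}$, and \eqref{crossnu} applies.
\end{proof}

From now on we assume (a). Put
\[
\alpha_1=\min(\alpha,1),\qquad D=1+\beta+4/\alpha,\qquad\theta=\frac\alpha{20D^2},\qquad I=[-\theta,\theta].
\]
We generate each $\xi_j$ by drawing a pair of independent copies and choosing one of them with a fair coin. The site $j$ is \emph{active} if the two copies differ by an amount in $[\alpha,\beta]$. This has probability at least $p$.

The map $\phi_{\xi_j}$ has the matrix
\[
T_j=\begin{pmatrix}\xi_j&-1\\1&0\end{pmatrix}=U(\xi_j)\mathsf R,\qquad
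U(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\quad
\mathsf R=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Our blocks are built from long stretches of sites, which contract, and pairs of sites, which create branching. The next two lemmas deal with these in turn.

\begin{lemma}\label{link}
There is an integer $k=O\big(\log D/(p\alpha_1^2)\big)$, depending only on $\alpha,\beta,p$, such that the upper left entry $\kappa$ of $T_k\cdots T_1$ satisfies
\[
\bbP(|\kappa|\ge1/\theta)\ge p^2/8 .
\]
\end{lemma}

\begin{proof}
Real matrices of determinant $\pm1$ act unitarily on $L^2(\bbR^2)$ by $\pi(Z)h=h\circ Z^{-1}$. Let $\Omega=\{(y_1,y_2)\mid|y_1|<|y_2|\}$. Call $h$ \emph{heavy} if $\|h1_\Omega\|^2\ge\|h\|^2/2$. For every $h$, either $h$ or $\pi(\mathsf R)h$ is heavy.

Let $h$ be a heavy unit vector. For $|s|\ge2$, the sets $\Omega$, $U(s)\Omega$ and $U(-s)\Omega$ are disjoint. So $h$ has norm at most $1/2$ on one of the last two, and
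\[
\|\pi(U(s))h-h\|=\|\pi(U(-s))h-h\|\ge\frac1{\sqrt2}-\frac12>\frac15 .
\]
For $|s|\ge\alpha$, we apply this to $\lceil2/\alpha\rceil s$. The triangle inequality then gives $\|\pi(U(s))h-h\|\ge\alpha_1/15$. Consequently the operator $P_j=\bbE\,\pi(U(\xi_j))$ satisfies
\[
\|P_jh\|^2=\|P_j^*h\|^2=1-\tfrac12\bbE\|\pi(U(\xi_j-\xi_j'))h-h\|^2\le\varrho^2,
\qquad\varrho^2=1-\frac{p\alpha_1^2}{450}.
\]
Now let $h=P_jh_0$ with $\|h_0\|=1$. If $h$ is heavy, then $\|h\|^2=\ip{h_0}{P_j^*h}\le\varrho\|h\|$, so $\|h\|\le\varrho$. Otherwise $\pi(\mathsf R)h$ is heavy. In both cases $\|P_{j+1}\pi(\mathsf R)h\|\le\varrho$. Thus $\|\bbE\,\pi(T_{j+1}T_j)\|\le\varrho$.

Let $\chi$ be the indicator of the unit disc. If $|\det Z|=1$, the image of the disc under $Z$ contains the disc of radius $1/\|Z\|$. So $\ip{\chi}{\pi(Z)\chi}\ge\|Z\|^{-2}\|\chi\|^2$. With $T=T_{k-1}\cdots T_2$, we conclude that
\begin{equation}\label{growth}
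\bbE\|Z_1TZ_2\|^{-2}\le\varrho^{\lfloor(k-2)/2\rfloor}
\end{equation}
for all fixed $Z_1,Z_2$ of determinant $\pm1$. Choose $k$ so that the right side is at most $\alpha^2\theta^2/8$. Since $\alpha\theta\ge1/(2D^4)$ and $D\ge5$, this can be done with $k$ of the stated size.

We have $\kappa=(\xi_k,-1)\,T\,(\xi_1,1)^{\mathsf T}$. Condition on the pairs at the sites $1$ and $k$, and suppose that both sites are active. The four values of $\kappa$ allowed by the two coins are the entries of $Z_1TZ_2$, for fixed matrices with $|\det Z_1|,|\det Z_2|\ge\alpha$. Normalize these matrices, and use \eqref{growth} with Markov's inequality. This gives $\|Z_1TZ_2\|\ge2/\theta$ with probability at least $1/2$. In that case some entry has modulus at least $1/\theta$, and the coins select it with probability $1/4$.
\end{proof}

For real $X,Y$, define $h_{X,Y}(\sigma)=Y-1/(X-\sigma)$ on $\bbT$. Note that $h_{X,Y}^{-1}=h_{Y,X}$.

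\begin{lemma}\label{connector}
Let $|X_1-X_2|$ and $|Y_1-Y_2|$ lie in $[\alpha,\beta]$. Among the four arcs $h_{X_i,Y_j}(I)$, there are two that are disjoint from each other and from $I$.
\end{lemma}

\begin{proof}
Put $J_i=\{1/(X_i-\sigma)\mid\sigma\in I\}$, so that the four arcs are $Y_j-J_i$. Since $2\theta<\alpha$, the arcs $J_1$ and $J_2$ are disjoint. We may assume $|X_1|\ge\alpha/2$. Then $J_1\subset[-4/\alpha,4/\alpha]$, and $J_1$ has length at most $2\theta D^2=\alpha/10$. So $Y_1-J_1$ and $Y_2-J_1$ are disjoint, and at most one of them meets $I$. If neither does, we are done.

Suppose then that $Y_1-J_1$ meets $I$ and $Y_2-J_1$ does not. If $Y_2-J_2$ misses $I$, take $Y_2-J_1$ and $Y_2-J_2$.

In the remaining case, $J_i$ contains a point within $\theta$ of $Y_i$ for $i=1,2$. In particular, $J_2$ contains a point of modulus at most $4/\alpha+\beta+2\theta\le D$. It follows that $|X_2-\sigma|\ge1/D-2\theta\ge1/(2D)$ on $I$, so $J_2$ has length at most $8\theta D^2=2\alpha/5$. Thus $Y_2-J_1$ and $Y_1-J_2$ lie within $\theta+2\alpha/5$ of $Y_2-Y_1$ and $Y_1-Y_2$, respectively. As $2\theta+2\alpha/5<\alpha$, they lie on opposite sides of $I$.
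\end{proof}

\begin{proof}[Proof of Proposition \ref{crossing} in case (a)]
Take $k$ from Lemma \ref{link}, and consider a block of $n_0=24+11k$ consecutive sites. Divide it, in order, into
\[
\mathsf C_1,\ \mathsf L_1,\ \mathsf C_2,\ \dots,\ \mathsf L_{11},\ \mathsf C_{12}.
\]
Each \emph{connector} $\mathsf C_j$ has two sites, and each \emph{link} $\mathsf L_j$ has $k$ sites. We use the same letters for the corresponding compositions of the maps $\phi_\xi$. Let $\Psi$ be the composition over the whole block.

Condition on the values $\xi$ in the links and on the pairs in the connectors. With probability at least $(p^2/8)^{11}p^{24}$, every link has $|\kappa|\ge1/\theta$ and every connector site is active. Suppose that this is so.

The matrix of $\mathsf L_j$ has determinant $1$ and upper left entry $\kappa_j\ne0$. Hence
\[
\frac1{\mathsf L_j(t)}=a_j+\frac{\kappa_j^{-2}}{t-b_j}
\]
for some real $a_j,b_j$. We use the coordinate $\rho=t-b_j$ at the entrance of this link, and $\sigma=1/t-a_j$ at its exit. At the two ends of the block we use the same formulas with $a_0=b_{12}=0$. In these coordinates,
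\[
\mathsf L_j(\rho)=\kappa_j^{-2}/\rho,\qquad\mathsf C_j=h_{X,Y},\qquad X=\xi-a_{j-1},\quad Y=\tilde\xi-b_j,
\]
where $\xi,\tilde\xi$ are the values at the two sites of $\mathsf C_j$. Both $\mathsf L_j$ and $\mathsf L_j^{-1}$ map $\bbT\setminus I$ into $I$.

Each connector has four equally likely states. For $j\ge7$, Lemma \ref{connector} provides two states whose arcs $\mathsf C_j(I)$ are disjoint from each other and from $I$. For $j\le6$, the same lemma with $X$ and $Y$ exchanged provides two states for which this is true of the arcs $\mathsf C_j^{-1}(I)$. With conditional probability $2^{-12}$, every connector is in one of its two selected states. Condition on this event too, and put
\[
B^+=\mathsf C_{12}\mathsf L_{11}\cdots\mathsf L_7\mathsf C_7(I),\qquad
B^-=\mathsf C_1^{-1}\mathsf L_1^{-1}\cdots\mathsf L_5^{-1}\mathsf C_6^{-1}(I).
\]
By induction on the number of connectors, each of $B^+$ and $B^-$ is uniformly distributed over $64$ pairwise disjoint arcs. A point outside $B^-$ enters $\mathsf L_6$ outside $I$ and leaves it inside $I$, so it ends in $B^+$. Lemma \ref{pingpong}, with $\epsilon=1/64$, gives $\nu\le1/2$ for the conditioned law of $\Psi$.

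For the rest of the law we use $\nu\le1$. By convexity,
\[
\nu(\Psi)\le1-\tfrac12\cdot2^{-12}(p^2/8)^{11}p^{24}=1-(p/2)^{46}.
\]
Thus $\nu(\Phi)\le\big(1-(p/2)^{46}\big)^{\lfloor n/n_0\rfloor}$. By \eqref{crossnu}, the proposition holds with $2\mu=(p/2)^{46}/n_0$. This $\mu$ is at least $c(p)\alpha_1^2/\log D$, as required.
\end{proof}

\end{document}
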